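# Cross ratios of Rankin–Selberg L-values and Deligne's conjecture for symmetric powers in low weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the cross-ratio formula predicted by Deligne's conjecture for all critical values of Rankin–Selberg $L$-functions of cohomological cuspidal representations over CM fields, and over totally real fields when the ranks have opposite parity. No self-duality and no spacing of Hodge numbers is assumed. We also prove that the vanishing of these values is Galois invariant. We deduce Deligne's conjecture for all symmetric powers of all newforms of weight at least 3, and for all even symmetric powers in weight 2, in particular for elliptic curves over $\mathbb Q$.

## 1. Introduction

Deligne's conjecture [De] determines a critical $L$-value up to an algebraic factor and prescribes the Galois action on that factor. The method of Harder and Raghuram [HR, Ra], extended by HosseiniJafari [Ho] to $G_2$ and the symmetric cube, verifies one consequence: the rationality of ratios of successive critical values. It needs two critical points, and it does not determine the values themselves.

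When the Hodge numbers do not interlace, the strongest general results on the values require them to be widely spaced.

* Chen [Ch] conjectured the cross-ratio formula below over $\mathbb Q$. He proved it when the product of the ranks is even and the weights are at least 5 and jointly 6-regular. He deduced Deligne's conjecture for all symmetric powers of newforms of weight $\kappa\ge5$. In lower weight it was known for $\mathrm{Sym}^n$ with $n\le2$, and with $n=3,4$ if $\kappa\ge3$; see the introduction of [Ch].
* Over CM fields, Grobner, Harris, Lin and Raghuram obtain a period formula for conjugate self-dual, 5-regular representations; see [GHLi].
* Galois invariance of central vanishing follows from [HR, Ra] when there is a second critical point. Clozel and Kret [CK] prove further cases for self-dual representations over totally real fields.

Call a cuspidal representation of $\mathrm{GL}_n$ *algebraic* if its twist by $|\det|^{(n-1)/2}$ is regular algebraic in the sense of [Cl]. Our $L$-functions omit the archimedean factors. By twisting, any critical point can be moved to $s=0$.

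**Theorem A.** *Let $k$ be a CM field, or let $k$ be totally real and $n+m$ odd. Let $\Pi,\Pi'$ and $\Sigma,\Sigma'$ be algebraic cuspidal representations of $\mathrm{GL}_n(\mathbb A_k)$ and $\mathrm{GL}_m(\mathbb A_k)$ with $\Pi_\infty\cong\Pi'_\infty$ and $\Sigma_\infty\cong\Sigma'_\infty$. Suppose $0$ is critical for $L(s,\Pi\times\Sigma)$, and let $\sigma\in\mathrm{Aut}(\mathbb C)$.*

1. *$L(0,\Pi\times\Sigma)=0$ if and only if $L(0,{}^\sigma\Pi\times{}^\sigma\Sigma)=0$.*
2. *If the denominator is nonzero, then*
$$\sigma\left(\frac{L(0,\Pi\times\Sigma)\,L(0,\Pi'\times\Sigma')}{L(0,\Pi\times\Sigma')\,L(0,\Pi'\times\Sigma)}\right)=\frac{L(0,{}^\sigma\Pi\times{}^\sigma\Sigma)\,L(0,{}^\sigma\Pi'\times{}^\sigma\Sigma')}{L(0,{}^\sigma\Pi\times{}^\sigma\Sigma')\,L(0,{}^\sigma\Pi'\times{}^\sigma\Sigma)}.$$

Over CM fields we prove a finer factorization, which depends only on the relative position of the Hodge numbers (Proposition 5.3).

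Let $f$ be a newform of weight $\kappa\ge2$, with Deligne periods $c^\pm=c^\pm(f)$ and $\delta=\delta(f)$. For a critical integer $m$ of $L(s,\mathrm{Sym}^nf)$, take $\pm$ to be the sign of $(-1)^m$. The period predicted in [De, §7] is
$$\Omega_{n,m}(f)=\begin{cases}(2\pi i)^{m(2r+1\pm1)/2}\,\delta^{r(r\pm1)/2}(c^+c^-)^{r(r+1)/2},&n=2r,\\ (2\pi i)^{m(r+1)}\,\delta^{r(r+1)/2}(c^\pm)^{(r+1)(r+2)/2}(c^\mp)^{r(r+1)/2},&n=2r+1.\end{cases}$$

**Theorem B.** *Suppose that $\kappa\ge3$, or that $\kappa=2$ and $n$ is even. For every critical $m$ and every $\sigma\in\mathrm{Aut}(\mathbb C)$,*
$$\sigma\left(\frac{L(m,\mathrm{Sym}^nf)}{\Omega_{n,m}(f)}\right)=\frac{L(m,\mathrm{Sym}^n\,{}^\sigma\! f)}{\Omega_{n,m}({}^\sigma\! f)}.$$

**Corollary C.** *Let $E/\mathbb Q$ be an elliptic curve with real and imaginary periods $\Omega^+,\Omega^-$. For every odd $r\ge1$,*
$$L(r+1,\mathrm{Sym}^{2r}E)\in\mathbb Q^\times\cdot(2\pi i)^{(r+1)(2-r)/2}(\Omega^+\Omega^-)^{r(r+1)/2}.$$

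For even $r$ there is no critical point. One case of the symmetric power conjecture is **not** proved here: the central value of $L(s,\mathrm{Sym}^nf)$ for $\kappa=2$ and odd $n\ge3$. In weight 2 we descend from a possibly nonsolvable extension, and the descent needs nonzero $L$-values.

For the symmetric cube over a CM field, the $L$-function studied in [Ho], Proposition 7.1 expresses each noncentral critical value through $L$-values of degree at most two.

**Method.** There are three new steps.

* We construct a rational Rankin–Selberg modular symbol for *two* Eisenstein classes (§3).
* We prove a nonvanishing theorem that supplies auxiliary representations fitting between consecutive Hodge numbers (§4). With the first step, it lets us complete any critical pair to an interlacing one (§5).
* We prove a potential tensor product functoriality in which the field is chosen *before* the auxiliary representation (§7).

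The use of auxiliary Eisenstein classes goes back to Mahnkopf, Grobner–Harris and Lin. Comparing $f$ with a CM form through cross ratios is Chen's idea. Section 4 is in the spirit of Burger–Sarnak and Harris–Li. We use the endoscopic classification for unitary groups [Mo, KMSW] in §§4 and 6.

## 2. Systems

Let $k$ be totally real or CM, with maximal totally real subfield $k^+$. Fix an embedding for each archimedean place $v$.

Let $\tau$ be algebraic cuspidal. The parameter of $\tau_v$, restricted to $\mathbb C^\times$, is a sum of characters $z^{-p}\bar z^{-q}$. The pairs $(p,q)\in\mathbb Z^2$ are the *Hodge types*, and $p+q$ is a constant, the *weight* [Cl]. The conjugate ${}^\sigma\tau$ is normalized so that its local parameters at finite places, and hence all Euler factors, are the $\sigma$-conjugates of those of $\tau$.

Order $\mathbb R^2$ by $(x,y)<(x',y')$ if $x<x'$ and $y<y'$. To a Hodge type attach
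$$\text{the black point }(p,-q)\qquad\text{and the white point }(-p-\tfrac12,\ q+\tfrac12).$$

A *system* is a formal sum $\tau_1\boxplus\dots\boxplus\tau_r$ of algebraic cuspidal representations whose black points form a strict chain at each $v$. It is *pure* if all $\tau_i$ have the same weight.

In a pair of systems $(\Pi,\Sigma)$ we draw $\Pi$ black and $\Sigma$ white. The pair is *critical* if at each $v$ all the points together form a chain. Equivalently, for any types $(p,q)$ of $\Pi$ and $(p',q')$ of $\Sigma$, exactly one of $p+p'$ and $q+q'$ is negative. This is Deligne's condition at $s=0$, unless $k$ is totally real and both ranks are odd. A critical pair *interlaces* if the ranks are $N$ and $N-1$ and the colours alternate. Interchanging $\Pi$ and $\Sigma$ swaps the colours and reverses the order.

For a critical pair of cuspidal representations of weights $w,w'$, the value $L(0,\Pi\times\Sigma)$ is finite. It is nonzero unless $w+w'=-1$, the *central* case. This follows from nonvanishing on the edge of the critical strip [Sh] and the functional equation.

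We say that $\Pi$ is *disjoint from* $\Sigma$ if the following holds for each constituent $\rho$ of $\Pi$. There is a finite place $v$, unramified over $k^+$, at which the supercuspidal support of $\rho_v$ is contained neither in that of $\Sigma_v^\vee$ nor in that of $\Sigma_v^\vee|\cdot|$. We call such a place a *witness*.

**Lemma 2.1.** *Let $(\Pi,\Sigma)$ be a critical pair of pure systems. If $\operatorname{rk}\Sigma\le2$, or if every constituent of $\Pi$ has rank at least $\operatorname{rk}\Sigma$, then $\Pi$ is disjoint from $\Sigma$.*

*Proof.* Let $\rho$ be a constituent and $e\in\{0,1\}$. Suppose first that $\rho$ and $\Sigma^\vee|\cdot|^e$ have different weights. Then containment fails at every unramified place, because the exponents of a unitary generic representation have mean zero and lie in $(-\frac12,\frac12)$ [JS].

The weights agree for at most one $e$. If containment held at almost all places for that $e$, then $\rho$ would be a constituent of $\Sigma^\vee|\cdot|^e$, by the classification theorem of [JS]. (For ranks 1 and 2, the central character supplies the other constituent.) This contradicts criticality. ∎

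Fix $\sigma\in\mathrm{Aut}(\mathbb C)$. If $X$ is a number attached to some representations, let $X^\sigma$ be the number attached to their conjugates. When both are nonzero, put
$$\partial X=\sigma(X)/X^\sigma.$$
An *archimedean constant* is a nonzero number depending only on $k$, $\sigma$ and the archimedean components of the systems involved.

## 3. A modular symbol for two Eisenstein classes

### 3.1. Eisenstein classes

Let $G=\mathrm{GL}_N$ and $X_N=G(k)\backslash G(\mathbb A)/C_N\mathbb R_{>0}$, where $C_N$ is a maximal connected compact subgroup of $G(k_\infty)$. Let $d$ be the number of archimedean places. Put $b_N=d\lfloor N^2/4\rfloor$ if $k$ is totally real, and $b_N=dN(N-1)/2$ if $k$ is CM.

Let $\tau$ be a system of rank $N$, with its constituents ordered by increasing weight. For $a\in\frac{N-1}2+\mathbb Z$, form the normalized induction
$$I(\tau)=\mathrm{Ind}_P^G(\tau_1\otimes\dots\otimes\tau_r)\otimes|\det|^a .$$

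By the chain condition, $I(\tau)_\infty$ is irreducible, generic and cohomological for an algebraic coefficient system $V$. Its cohomology begins in degree $b_N$. In that degree every character $\varepsilon$ of $\pi_0(k_\infty^\times)$ occurs once if $N$ is even, and a single character occurs, once, if $N$ is odd [JLS, §1.1]. Fix an $\varepsilon$ that occurs.

At a finite place, $I(\tau)_v$ is a standard module. To see this, write each $\tau_{i,v}$ as induced from essentially square-integrable representations. Two of these that are out of Langlands order have exponents differing by less than 1. They are therefore unlinked and can be interchanged.

The chain condition gives $\tau_i\not\cong\tau_j$ and $\tau_i\not\cong\tau_j|\cdot|$ for $i\ne j$. The inducing point lies in the closed positive chamber. Hence the intertwining operators, and with them the Eisenstein series, are holomorphic there [MW1].

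A subscript $\tau$ will denote the generalized eigenspace for the unramified Hecke eigenvalues of $I(\tau)$. We claim that Eisenstein series induce an isomorphism
$$I(\tau)_f\ \cong\ \mathcal H(\tau):=H^{b_N}(X_N,V)_\tau[\varepsilon].\tag{3.1}$$

By [Fr, FS, JS], $H^*(X_N,V)_\tau$ is the relative Lie algebra cohomology of the span of the Taylor coefficients of these Eisenstein series. This span is a quotient of $\mathrm{Ind}_P^G(\bigotimes\tau_i\otimes\mathbb C[\mathfrak a_P^G])\otimes|\det|^a$. The quotient map is injective: since the $\tau_i$ are distinct, the inducing section can be read off from the constant term. Now apply Delorme's lemma [BW, III.3.3]. The polynomial factor replaces $\bigwedge^*(\mathfrak a_P^G)^*$ by its degree zero part, so it does not alter the lowest degree. This proves (3.1).

Fix a generator of the archimedean cohomology line in the Whittaker model of $I(\tau)_\infty$. Taking global Whittaker coefficients then attaches to $x\in\mathcal H(\tau)$ a Whittaker function $W_x$ on $G(\mathbb A_f)$. The map $x\mapsto W_x$ is nonzero by Shahidi's formula [Sh, Ch. 7].

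Let $u\in\widehat{\mathbb Z}^\times$ be the cyclotomic character of $\sigma$. Put
$$t_\sigma=\mathrm{diag}(u^{1-N},\dots,u^{-1},1),\qquad {}^\sigma W(g)=\sigma(W(t_\sigma g)).$$
Betti cohomology gives a $\sigma$-linear isomorphism $\sigma_*:\mathcal H(\tau)\to\mathcal H({}^\sigma\tau)$. By uniqueness of Whittaker functionals on $I(\tau)_f$, there is $\beta(\tau)\in\mathbb C^\times$ with
$$W_{\sigma_*x}=\beta(\tau)\,{}^\sigma W_x .$$

Changing $a$ or the generators, or inverting the additive character, multiplies $\beta(\tau)$ by an archimedean constant. For cuspidal $\tau$ we have $\beta(\tau)=\partial p(\tau)$, where $p(\tau)$ is the Betti–Whittaker period of [RS].

**Proposition 3.1.** *Let $k$ be CM. Let $\Pi\boxplus C$ be a system in which no weight of $\Pi$ exceeds a weight of $C$. Then*
$$\beta(\Pi\boxplus C)=c\,\beta(\Pi)\beta(C)\,\partial L(1,\Pi\times C^\vee),$$
*where $c\neq0$ depends only on $\sigma$ and on the archimedean components and central characters of $\Pi$ and $C$.*

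*Proof.* This is the argument used in [GL, Ch]. Let $Q$ be the standard parabolic whose two blocks have the ranks of $\Pi$ and $C$. By induction in stages, a class $x$ is represented by the Eisenstein series of a section with values in the automorphic realization of $I(\Pi)\otimes I(C)$.

Restrict $x$ to the Borel–Serre face of $Q$, and project to the eigenspace of $(\Pi,C)$ for the Hecke algebra of the Levi. The result is the class of that section. By Kostant's theorem, this identifies $\mathcal H(\Pi\boxplus C)$ with the unnormalized induction of $\mathcal H(\Pi)\otimes\mathcal H(C)$, compatibly with $\sigma_*$ up to an archimedean constant.

Let $S$ be a large finite set of finite places. By Shahidi's formula, $W_x$ restricted to $G(k_S)$ is the product of an archimedean constant, $L^S(1,\Pi\times C^\vee)^{-1}$, and the Jacquet integral of the Whittaker functions of the two blocks. The Jacquet integral stabilizes on a compact open subgroup, so it is a finite sum. Moving $t_\sigma$ through it produces the elements $t_\sigma$ of the two blocks and a central element of the Levi. The Euler factors in $S$ are finite and compatible with $\sigma$. The formula follows. ∎

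### 3.2. The pairing

**Theorem 3.2.** *Let $(\tau,\tau')$ interlace, with ranks $N$ and $N-1$, and let $\tau$ be disjoint from $\tau'$. For signs $\varepsilon,\varepsilon'$ determined by the archimedean components,*
$$\sigma\big(L(0,\tau\times\tau')\big)=c\,\gamma(\tau')\,\beta(\tau)\beta(\tau')\,L(0,{}^\sigma\tau\times{}^\sigma\tau').$$
*Here $c$ is an archimedean constant. The factor $\gamma(\tau')$ is a root of unity depending only on $\sigma$ and on the restriction of the central character of $\tau'$ to $\widehat{\mathbb Z}^\times$.*

*Proof.* Put $H=\mathrm{GL}_{N-1}\subset G$. Choose the twists with $a+a'=-\frac12$, so that $L(\frac12,I(\tau)\times I(\tau'))=L(0,\tau\times\tau')$. Interlacing is the branching condition $\mathrm{Hom}_H(V\otimes V',\mathbb C)\ne0$.

The space $\widetilde X=H(k)\backslash H(\mathbb A)/C_{N-1}$ has dimension $b_N+b_{N-1}$. Choose the signs so that $\varepsilon\varepsilon'$ is its orientation character. Let $T$ be a finite set containing a witness for each constituent of $\tau$. We fix a deep level away from $T$ and pass to the limit over the levels at $T$.

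*Step 1: the relevant part of the boundary.* Call a proper nonzero subspace $D\subset k^N$ *special for* $g\in G(k_T)$ if $g^{-1}(D\otimes k_T)$ lies in $k_T^{N-1}$ or contains the last basis vector $e_N$. In the Borel–Serre compactification $\overline X_N$, let $Y$ be the image of
$$\bigcup_D\ \overline{e(D)}\times\{g\in G(\mathbb A_f): D\text{ is special for }g_T\},$$
where $\overline{e(D)}$ is the closed face of the stabilizer of $D$. The set $Y$ is closed. It is stable under $H(k_T)$ and under the Hecke operators of $G$ away from $T$.

The map $\widetilde X\to\overline X_N\smallsetminus Y$ is proper. Indeed, take a divergent sequence in a Siegel set of $H$, with torus coordinates $t_1,\dots,t_{N-1}$. After passing to a subsequence, we can insert $t_N=1$ at a fixed position in their order. The sequence then lies in a Siegel set of $G$ for a Borel subgroup containing that of $H$. Every member of the corresponding flag is special for every element of $H(k_T)$. So all limit points lie in $Y$.

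Pullback, cup product and integration therefore give an $H(k_T)$-invariant pairing
$$\ell:H^{b_N}(\overline X_N,Y;V)\times\mathcal H(\tau')\to\mathbb C ,$$
and this pairing commutes with $\sigma$.

*Step 2: removing the boundary.* For a proper parabolic $Q$ with Levi $M=\prod\mathrm{GL}_{a_j}$, let $Z_Q\subset G(k_T)$ be the set of elements for which all members of its flag are special. The cohomology of the face of $Q$ is induced from $H^*(X_M,H^*(\mathfrak n_Q,V))$. Cover $Y$ by closed sets according to $\dim D$. The terms of the Mayer–Vietoris spectral sequence are then the spaces of sections of these induced representations over $Z_Q$.

The set $Q(k_T)\backslash Z_Q$ is a finite union of closed $H(k_T)$-orbits, indexed by the step $j_0$ at which $e_N$ enters the flag. The stabilizer of a point is a parabolic subgroup of $H$ with Levi
$$\mathrm{GL}_{a_{j_0}-1}\times\prod_{j\ne j_0}\mathrm{GL}_{a_j}.$$
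There is at least one $j\ne j_0$. On that block, the square roots of the modulus characters for $G$ and $H$ differ by $|\det|^{\pm1/2}$. By [Fr, JS], in the $\tau$-eigenspace the cuspidal support of that block is a nonempty subsum of $\tau|\cdot|^a$.

Hence every irreducible $H(k_T)$-subquotient of $H^*(Y,V)_\tau$ has supercuspidal support containing that of $\tau_{i,T}|\cdot|^{a\pm1/2}$, for some $i$ and some sign. This is a closed condition on the Bernstein variety of $H(k_T)$. By disjointness it fails for $I(\tau')_T^\vee$, whose support is that of $\tau_T'^\vee|\cdot|^{a+1/2}$.

Choose $z$ in the Bernstein centre of $H(k_T)$ that vanishes on this closed set and equals $1$ on $I(\tau')^\vee_T$. Then $z$ is locally nilpotent on $H^*(Y,V)_\tau$, while $\ell(z\tilde x,y)=\ell(\tilde x,y)$. So $z$ is locally nilpotent on the kernel and cokernel of
$$j:H^{b_N}(\overline X_N,Y;V)_\tau[\varepsilon]\to\mathcal H(\tau).$$
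It follows that $\ell$ descends to a pairing $\langle x,y\rangle$ on $\operatorname{im}(j)\times\mathcal H(\tau')$. The same holds for the conjugate pair, and
$$\sigma\langle x,y\rangle=\langle\sigma_*x,\sigma_*y\rangle.\tag{3.2}$$

*Step 3: the pairing is an integral.* Represent $x$ by an Eisenstein differential form $\alpha$. The argument of Step 2 applies equally to the constant terms of its coefficients along $Q$, restricted to $g_T\in Z_Q$. After replacing $x$ and $\alpha$ by $z^ex$ and $z^e\alpha$ with $e$ large, these restrictions vanish. This does not change $\langle x,y\rangle$.

By approximation by constant terms [MW2, I.2.10], $\alpha$ now vanishes to infinite order along the faces in $Y$ and has moderate growth along the other faces. The same is true of its derivatives.

Forms with these properties give a fine resolution of the extension by zero of $V$ from $\overline X_N\smallsetminus Y$. Away from $Y$, this is the Poincaré lemma with moderate growth. At a point of $Y$, integration from the face along a rapidly decreasing corner coordinate is a contracting homotopy.

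Thus $\alpha$ defines a lift of $x$ under $j$. By Step 1 its pullback to $\widetilde X$ is rapidly decreasing. By Stokes' theorem,
$$\langle x,y\rangle=\int_{\widetilde X}\alpha\wedge\alpha',$$
where $\alpha'$ is the Eisenstein form representing $y$.

*Step 4: unfolding.* For each standard maximal $Q$, the set $Z_Q$ contains the mirabolic subgroup of $G(k_T)$. So the coefficients $\varphi$ of $\alpha$ are cuspidal functions on the adelic mirabolic subgroup, and they have the usual Whittaker expansion there. The entire function
$$\int_{H(k)\backslash H(\mathbb A)}\varphi(h)\varphi'(h)|\det h|^{s-1/2}\,dh$$
therefore unfolds for $\operatorname{Re}s\gg0$ to the Rankin–Selberg integral of the two Whittaker functions. We obtain
$$\langle x,y\rangle=c_\infty\,L(0,\tau\times\tau')\,Z(W_x,W_y).\tag{3.3}$$

Here $c_\infty$ is the archimedean modular symbol times the archimedean $L$-factor, which is finite. By the main theorem of [JLS], that symbol is nonzero for all generic cohomological representations satisfying the branching condition.

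The form $Z$ is the product of the normalized local integrals at the finite places. It is nonzero because the local components are standard modules [JPSS]. It is invariant under $z$, so it is nonzero on $\operatorname{im}(j)\times\mathcal H(\tau')$.

Each coefficient of a local integral, viewed as a series in $q_v^{-s}$, is a finite sum. The element $t_\sigma$ of $G$ is $u^{-1}$ times that of $H$. Hence $\sigma Z(W,W')$ and $Z({}^\sigma W,{}^\sigma W')$ differ by the value of the central character of ${}^\sigma\tau'$ at $u^{\pm1}$. Substituting (3.3) into (3.2) proves the theorem. ∎

**Complement 3.3.** Following Mahnkopf, when $k=\mathbb Q$ and $\tau$ has odd rank we also allow $\tau'$ to contain one *Eisenstein pair*
$$\xi_1|\cdot|^m\boxplus\xi_2,\qquad m\ge1,\quad \xi_1\ne\xi_2\text{ Dirichlet characters},\quad\xi_1\xi_2(-1)=(-1)^{m+1}.$$
We assign it the Hodge types $(-m,0)$ and $(0,-m)$ of its discrete series constituent at infinity. *Theorem 3.2 remains true in this case, provided $L(0,\tau\times\tau')$ is finite and nonzero.*

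The only change is that the generic cohomological representation is now a proper submodule of the standard module $I(\tau')_\infty$. We use forms with coefficients in that submodule.

In Delorme's lemma the two characters contribute $1$ to the length of the Kostant representative, as they do for $\mathrm{GL}_2$ in the positive chamber. Any other two blocks, of ranks $n_i$ and $n_j$, contribute $n_in_j/2$. So the lowest degree is still $b_{N-1}$, and $\mathcal H(\tau')$ is either $0$ or $I(\tau')_f$.

Formula (3.3) shows that the classes of our forms are nonzero. So the map between the archimedean cohomology lines is nonzero, and (3.1) holds. It also holds for ${}^\sigma\tau'$, which has the same archimedean data. The rest of the proof is unchanged.

## 4. Nonvanishing of central values

**Proposition 4.1.** *For each $a\ge1$ there is a constant $c(a)$ with the following property. Suppose we are given:*

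* *a CM field $K$;*
* *distinct unitary cuspidal representations $\Theta_1,\dots,\Theta_t$ over $K$, of total rank $a$, with $\Theta_i^c\not\cong\Theta_j^\vee$ for all $i,j$;*
* *a finite set $T$ of finite places of $K^+$, unramified in $K$;*
* *a split place $v_1\notin T$ and a supercuspidal representation $\varrho$ of $\mathrm{GL}_{2a}(K^+_{v_1})$;*
* *at each archimedean place, $2a$ numbers $h_i\in\frac12+\mathbb Z$ with mutual distances at least $c(a)$.*

*Then there is a conjugate self-dual cuspidal representation $B_0$ of $\mathrm{GL}_{2a}(\mathbb A_K)$ with $L(\frac12,B_0\times\Theta_i)\ne0$ for all $i$. It has archimedean parameters $\bigoplus(z/\bar z)^{h_i}$, is unramified above $T$, and is an unramified twist of $\varrho$ at a place above $v_1$.*

*Proof.* Let $G=U(a,a)$ over $K^+$. Let $P=\mathrm{GL}_a\ltimes U$ be its Siegel parabolic and $N$ a maximal unipotent subgroup.

Let $\mathcal W$ be the Weil representation of $G$ on functions on $\mathbb A_K^a$, with theta series $\theta$. Let $I$ be unitarily induced from $\Theta=\boxplus\Theta_i$, twisted so as to cancel the splitting character of $\mathcal W$. The inducing datum has trivial stabilizer in the Weyl group. So the Eisenstein series $E$, which are holomorphic on the unitary axis, embed $I$ in the space of automorphic forms.

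*Step 1: local decomposition.* At every place there is a generic character $\psi$ such that, as unitary representations,
$$\mathcal W_v\,\widehat\otimes\,I_v\cong L^2(N_v\backslash G_v,\psi).\tag{4.1}$$

Indeed, $\mathrm{GL}_a(K_v)$ has an orbit of full measure on $K_v^a$, whose stabilizer is the mirabolic subgroup $P_a$. Hence $\mathcal W_v|_P$ is induced from a character of $P_aU$, given on $U$ by the additive character of the last diagonal entry. The restriction of the unitary generic representation $\Theta_v$ to $P_a$ is the Gelfand–Graev representation (Jacquet–Shalika, Bernstein, Baruch). The projection formula and induction in stages give (4.1).

Let $S$ consist of $T$, $v_1$ and the archimedean places. Choose $f=\bigotimes_{v\in S}f_v$ acting nontrivially on (4.1), as follows.

* At $v\in T$, take the unit of a hyperspecial Hecke algebra.
* At $v_1$, take a suitable function in the Bernstein component of $\varrho^\vee$. This is possible since $\varrho^\vee$ is generic.
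* At an archimedean place, take a suitable $K_\infty$-finite matrix coefficient projecting to the $\psi$-generic discrete series with parameter $(-h_i)$. That representation occurs discretely in (4.1) [Wal, Ch. 15].

On a Siegel set, $\theta$ and $E$ are bounded by a multiple of the modulus character of the Borel subgroup. Hence
$$|\theta E(xg)|\le C(x)\prod_{v\mid\infty}\|g_v\|^M\qquad(g\in G_\infty),$$
where $C$ has moderate growth and $M$ depends only on $a$. By [TV], $f_v$ is integrable against $\|g\|^M$ once the parameter is far enough from the walls. This defines $c(a)$, independently of $K$. In particular the right convolution $R(f)(\theta E)$ is defined.

*Step 2: $R(f)(\theta E)\neq0$ for some $\theta$ and $E$.* Choose smooth $K_\infty$-finite vectors $\phi,\phi'\in\mathcal W_S$ and $\Phi,\Phi'\in I_S$ with
$$\int_{G_S}f(g)\langle g\phi,\phi'\rangle\langle g\Phi,\Phi'\rangle\,dg\ne0.\tag{4.2}$$
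Suppose that $R(f)(\theta E)=0$ for these $\phi,\Phi$ and all choices of vectors outside $S$. Left translation of $\theta$ or of $E$ by the $S$-component of a rational element only changes its vector outside $S$. So weak approximation gives
$$\int_{G_S}f(g)\,\theta(x_1g)E(x_2g)\,dg=0\qquad\text{for all }x_1,x_2\in G_S.\tag{4.3}$$

Consider the functionals "evaluate at $1$" obtained by varying the vectors outside $S$. They separate the points of $\mathcal W_S$, as one sees by shrinking supports outside $S$. They separate the points of $I_S$, by weak approximation and the injectivity of the Eisenstein map.

The translates of $\phi$ and $\Phi$ by the support of $f$ lie in admissible $G_\infty$-modules. On these modules, every $K_\infty$-finite functional is therefore a finite sum of evaluation functionals composed with $K_\infty$-isotypic projectors. Integrating (4.3) against characters of $K_\infty\times K_\infty$ now contradicts (4.2).

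*Step 3: the $L$-value.* The function $R(f)(\theta E)$ is an automorphic form, and it is cuspidal because of $f_{v_1}$. So there are a cuspidal representation $\pi$ of $G$ with the prescribed local types and a form $\varphi\in\pi$ such that $\int\varphi\,\theta E\ne0$.

Let $B_0$ be the base change of $\pi$. It is cuspidal because of $v_1$. Hence $\pi$ is everywhere tempered [Mo, Ca].

Our integral is the value at $s=0$ of the Rankin–Selberg integral for $U(a,a)\times\mathrm{GL}_a$ [Wat; GRS, Ch. 3], whose unfolding uses only the cuspidality of $\varphi$. For a large finite set $S'$, that integral is a finite sum of terms
$$\frac{\prod_iL^{S'}(s+\frac12,B_0\times\Theta_i)}{L^{S'}(2s+1,\Theta,\mathrm{As}^\pm)}\prod_{v\in S'}Z_v(s).$$
The denominator does not vanish at $s=0$ [Sh].

Each $Z_v$ converges absolutely near $s=0$. Indeed, $\pi_v$ is tempered and the exponents of $\Theta_v$ lie in $(-\frac12,\frac12)$. In Iwasawa coordinates the integrand is therefore bounded by
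$$\prod_i|t_i|^{1/2+\operatorname{Re}s}\max(|t_i|,|t_i|^{-1})^e\qquad\text{for some }e<\tfrac12,$$
times a function rapidly decreasing in $t_a$ and in the $t_i/t_{i+1}$.

So the numerator is nonzero at $s=0$. Its factors are holomorphic there, so each of them is nonzero. ∎

We use the proposition in the following form. Suppose we are given algebraic cuspidal representations of one colour, of weight $w$ and of total rank at most $a$. At each place, prescribe $2a$ points of the other colour, of weight $-1-w$ and spaced at least $c(a)$ apart. Then:

> There is an algebraic cuspidal $B=B_0\otimes\xi$ with these points, whose central values against all the given representations are nonzero. The character $\xi$ can be as ramified as we like above $T$.

To see this, choose $\xi$ with the required absolute value and archimedean parity, and with $\xi\xi^c$ highly ramified at a further split place. Twist the given representations by $\xi$, remove repetitions, and add characters to reach rank $a$.

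## 5. Completion and the proof of Theorem A

A *frame* consists, at each archimedean place, of finite sets of points $J_1<\dots<J_M$, called *slots*. Each slot has a single colour. We require that between two consecutive slots of the same colour there exists a point of the other colour. If $k$ is totally real, we also require that $M$ is odd and that the frame is symmetric under $(x,y)\mapsto(-y,-x)$.

A pair of systems *fits* the frame if it has exactly one point in each slot and no other points. A critical pair of pure systems (of odd total rank, if $k$ is totally real) fits the frame formed by its own points: adding $(\frac12,\frac12)$ to a point gives the intermediate point required.

**Lemma 5.1.** *Let $\Pi_i$ and $\Sigma_j$ be finitely many systems. Suppose that all pairs $(\Pi_i,\Sigma_j)$ fit one frame, and that each $\Pi_i$ is disjoint from each $\Sigma_j$. Then there are systems $C$ and $B$ such that every pair $(\Pi_i\boxplus C,\ \Sigma_j\boxplus B)$ satisfies the hypotheses of Theorem 3.2, and*
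$$L(0,\Pi_i\times B)\,L(0,C\times\Sigma_j)\,L(0,C\times B)\ne0.$$

*Proof.* Let $T$ be a finite set of witnesses. We add cuspidal representations one at a time. At each place of $T$, each will be a twist of an unramified representation by a character whose conductor exceeds those of all characters in the earlier supercuspidal supports. This preserves disjointness.

First let $k$ be CM. For each place $v$ and each two consecutive slots of the same colour, choose an intermediate point $b$ of the other colour. By §4, add a representation of that colour having $b$ as a point at $v$. Put all its other points, at all places, far above the existing points and far from each other. Require its central values against the existing constituents of the opposite colour to be nonzero. Its noncentral values are nonzero automatically.

Fix in advance one weight for black characters and one for white characters, so that no pairing involving them is central. After the additions above, consecutive points of equal colour occur only far apart. Insert points of the two fixed weights so that the colours alternate and both ends are black.

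The number of black insertions minus the number of white insertions does not depend on $v$. After adding further pairs at the top, both numbers are independent of $v$. Over a CM field every infinity type of constant weight is that of a Hecke character. So the inserted points are realized by characters.

Now let $k$ be totally real. Choose a CM quadratic extension $K$ in which $T$ splits. Carry out the construction over $K$ for the half of the frame from the middle slot upwards. Then induce each added representation to $k$. Induction adds the mirror images of its points, and $L(s,\Theta\times\mathrm{AI}(B))=L(s,\Theta_K\times B)$. ∎

Let $\Pi,\Pi'$ be pure systems with the same archimedean component. When both $L$-values are nonzero, put
$$R(\Sigma)=\frac{\partial L(0,\Pi\times\Sigma)}{\partial L(0,\Pi'\times\Sigma)}.$$
This is multiplicative in $\Sigma$.

**Corollary 5.2.** *Let $(\Pi,\Sigma_1)$ and $(\Pi,\Sigma_2)$ fit one frame. Assume that $\Pi,\Pi'$ are both disjoint from $\Sigma_1,\Sigma_2$, or that $\Sigma_1,\Sigma_2$ are both disjoint from $\Pi,\Pi'$.*

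1. *The vanishing of each of the four $L$-values is invariant under $\sigma$.*
2. *Assume all four are nonzero. If $k$ is totally real, assume also that $\Sigma_{1,\infty}\cong\Sigma_{2,\infty}$ or that $\Pi$ has odd rank. Then $R(\Sigma_1)=R(\Sigma_2)$.*

*Proof.* In the first case of disjointness, apply Lemma 5.1 and then Theorem 3.2. If $L(0,\Pi\times\Sigma_j)\ne0$, the $L$-value of the completed pair is nonzero. So its conjugate is nonzero, and hence so is every factor of the conjugate. Applying this also with $\sigma^{-1}$ proves (1).

Dividing the formulas for $\Pi$ and $\Pi'$ gives
$$R(\Sigma_j)R(B)=\beta(\Pi\boxplus C)/\beta(\Pi'\boxplus C).$$
The extra assumption ensures that the sign $\varepsilon$ on the right does not depend on $j$. This proves (2).

In the second case, swap the colours. The right side acquires the factor $\gamma(\Pi\boxplus C)/\gamma(\Pi'\boxplus C)$, which is also independent of $j$. ∎

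The same proof of (2) applies when $\Sigma_1,\Sigma_2$ are Eisenstein pairs with finite $L$-values and $\Pi,\Pi'$ are disjoint from them, by Complement 3.3.

**Proof of Theorem A.** By symmetry assume $n\ge m$. Apply Lemma 2.1 and Corollary 5.2. If the numerator in (2) vanishes, use (1). ∎

For the rest of this section let $k$ be CM and $n=\operatorname{rk}\Pi$. Call a pure system $\Sigma$ *admissible* if $(\Pi,\Sigma)$ is critical, both $L$-values in $R(\Sigma)$ are nonzero, and one of the two disjointness conditions holds.

The *position* $I_j(\Sigma)\in\{0,\dots,n\}^d$ records, at each place, the number of points of $\Pi$ below the $j$-th point of $\Sigma$.

**Proposition 5.3.** *There is a function $y:\{0,\dots,n\}^d\to\mathbb C^\times$ such that*
$$R(\Sigma)=\prod_jy(I_j(\Sigma))$$
*for every admissible $\Sigma$. Write $y(t)$ for $y(t,\dots,t)$. If $\Pi$ and $\Pi'$ have the same central character, then*
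$$y(0)y(n)=1,\qquad\prod_{t=1}^{n-1}y(t)=\frac{\beta(\Pi)}{\beta(\Pi')}.$$

*Proof.* All auxiliary representations are taken highly ramified at the relevant witnesses, as in Lemma 5.1. By Corollary 5.2, all admissible characters lying above $\Pi$ at every place have the same value of $R$. Call it $\rho$.

A *probe* is an admissible cuspidal $B$ whose points other than the lowest lie above $\Pi$ and are widely spaced. The lowest points form its *head*, and the others its *tail*. Probes with any head comparable to $\Pi$ exist: use a character if the weight is noncentral, and §4 otherwise.

For a probe $B$, let $B^\flat$ be a sum of $\operatorname{rk}B-1$ characters of noncentral weight, whose points are within distance 1 of the tail. Put
$$\widehat R(B)=R(B)/R(B^\flat)=R(B)\rho^{1-\operatorname{rk}B}.$$

Consider finitely many admissible systems. For each of them and each $j$, choose a probe $B_j$ whose head consists of its $j$-th points. Put all tails far above the given points and far from each other.

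The systems $\Sigma\boxplus(\boxplus_jB_j^\flat)$ and $\boxplus_jB_j$ fit one frame with $\Pi$. Hence $R(\Sigma)=\prod_j\widehat R(B_j)$.

If the heads of two of the chosen probes $B,B'$ have the same position, then $B\boxplus B'^\flat$ and $B'\boxplus B^\flat$ fit one frame with $\Pi$. Hence $\widehat R(B)=\widehat R(B')$.

Thus a function $y$ exists for any finite collection. Include in every collection one fixed character above $\Pi$ and one fixed probe for each position. These determine $y$, so it does not depend on the collection. Note that $y(n)=\rho$.

For the last assertions, let $w$ be the weight of $\Pi$. Take probes $B_1,\dots,B_{n-1}$ of weight $-1-w$, with heads in positions $1,\dots,n-1$. Let $e$ be the total length of their tails. Let $C$ be a sum of $e$ black characters of weight $w+2$, with one point just above each tail point.

The pair $(\Pi\boxplus C,\ \boxplus B_t)$ interlaces and has nonzero $L$-value, and likewise for $\Pi'$. Theorem 3.2 and Proposition 3.1 give
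$$\rho^e\prod_{t=1}^{n-1}y(t)=\frac{\beta(\Pi\boxplus C)}{\beta(\Pi'\boxplus C)}=\frac{\beta(\Pi)}{\beta(\Pi')}\,R(C^\vee|\cdot|)=\frac{\beta(\Pi)}{\beta(\Pi')}\,\rho^e.$$

Finally, add two white characters of weight $-w$, one below all points and one above. Apply Theorem 3.2 with the colours swapped. It gives the first equality again, with an extra factor $y(0)y(n)$ on the left. So $y(0)y(n)=1$. ∎

## 6. Asai values

Let $K$ be a CM field, and let $\sigma$ fix its Galois closure. Call a system $\Pi$ of rank $n$ *Hermitian* if all constituents of $\Pi^u=\Pi|\cdot|^{(n-1)/2}$ are conjugate self-dual. Put $A(\Pi)=L(1,\Pi^u,\mathrm{As}^{(-1)^n})$. This number is finite and nonzero.

We use the theorem of Grobner, Harris and Lapid [GHLa], in the equivariant form given in [GL, §1]; its archimedean hypothesis is proved in [Su]. It states:
$$\text{for cuspidal Hermitian }\Pi,\quad\partial A(\Pi)/\beta(\Pi)\text{ is an archimedean constant.}\tag{6.1}$$

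**Proposition 6.1.** *Let $\Pi,\Pi'$ be Hermitian of rank $n\ge2$, with the same archimedean component. Suppose that $\Pi$ is cuspidal, and that $\Pi'^u$ is the base change of an automorphic representation $\pi$ of a totally definite unitary group $U(V)$. Then*
$$\partial A(\Pi)/\partial A(\Pi')=\beta(\Pi)/\beta(\Pi').$$

*Proof.* Choose a hyperplane $V'\subset V$ and an irreducible constituent of $\pi_\infty|_{U(V')}$. Choose a split place where $\pi$ is unramified, and a ramified supercuspidal Bernstein component of $\mathrm{GL}_{n-1}$ there. By the Kirillov model, this component occurs in the restriction of $\pi$.

Evaluation functionals separate points, as in Step 2 of §4. So some form in $\pi$ restricts to a nonzero function on $U(V')$ having these local types. Hence there is an automorphic representation $\pi'$ of $U(V')$, with the dual local types, such that the $U(V')$-period $\mathcal P$ is nonzero on $\pi\otimes\pi'$. Its base change $B^u$ is cuspidal.

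The Ichino–Ikeda formula [BCZ, Theorem 1.1.6.1] applies, since $\pi\otimes\pi'$ has a generic parameter and is everywhere tempered. Up to a power of 2, it reads
$$\mathcal P(\varphi)\mathcal P(\varphi^\vee)=\Delta\,\frac{L(\frac12,\Pi'^u\times B^u)}{A(\Pi')A(B)}\ \alpha_\infty(\varphi,\varphi^\vee)\prod_{v<\infty}\alpha_v^\natural(\varphi,\varphi^\vee).$$
Here $\alpha_\infty$ and $\alpha_v^\natural$ are the integrals of matrix coefficients over $U(V')$, normalized by the local $L$-factors at finite places. We give the archimedean group volume 1 and use a rational measure at the finite places. The constant $\Delta$ depends only on $K$ and $n$.

The periods and local integrals are compatible with $\sigma$, as observed in [GL]:

* Automorphic forms on definite groups are functions on finite sets with values in algebraic representations. The periods and the invariant pairing are finite sums.
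* The integral $\alpha_\infty$ is an algebraic projection onto invariants.
* By the Cartan decomposition and Casselman's asymptotics, each local integral at a finite place is a finite sum of multiple geometric series with polynomial coefficients. These converge for the conjugate representations too, since those are also tempered.

Therefore $\partial\big(L(\frac12,\Pi'^u\times B^u)/A(\Pi')A(B)\big)$ is an archimedean constant.

The pair $(\Pi',B|\cdot|^{n-1})$ satisfies the hypotheses of Theorem 3.2, and its $L$-value is $L(\frac12,\Pi'^u\times B^u)\neq0$. The factor $\gamma$ is trivial, because the central character of $B^u$ is trivial on $\mathbb A_{K^+}^\times$. Using (6.1) for $B$, we find that $\partial A(\Pi')/\beta(\Pi')$ takes the same value for all $\Pi'$ as in the statement with the given archimedean component.

Some such $\Pi'$ is cuspidal: on $U(V)$, take a form with the given archimedean type that is supercuspidal at a split place. Now (6.1) finishes the proof. ∎

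## 7. Tensor products

### 7.1. A product formula

Let $K$ be CM, and let $\pi$ be algebraic cuspidal on $\mathrm{GL}_2(\mathbb A_K)$. Assume that $S^i=\mathrm{Sym}^i\pi$ is automorphic, and a pure system, for $i\le n$. Choose $\pi_0=\chi_1\boxplus\chi_2$ with the same archimedean component and central character as $\pi$. Put $S_0^i=\mathrm{Sym}^i\pi_0$. Let $R_i$ and $y_i$ be the functions of §5 for the pair $(S^i,S_0^i)$.

**Proposition 7.1.** *Let $B$ be algebraic cuspidal, with $(S^n,B)$ critical. Assume that:*

1. *the tensor product $\pi\boxtimes B$ is automorphic and is a pure system;*
2. *$L(0,S^i\times\chi_1^a\chi_2^bB)\ne0$ whenever $i,a,b\ge0$ and $i+a+b=n$;*
3. *either $B$ is a character, or $B$ is a ramified twist of an unramified representation at a place where $K/K^+$, $\pi$ and $\pi_0$ are unramified.*

*Then*
$$R_n(B)=\prod_{j=0}^{n-1}R_1(\chi_1^j\chi_2^{n-1-j}B)^{(j+1)(n-j)}.$$

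*Proof.* Let $\Sigma=\chi_1^a\chi_2^bB$, with $i\ge1$ and $i+1+a+b=n$. Condition (3) gives disjointness, and (2) gives nonvanishing. So Corollary 5.2 yields
$$R_i(\pi\boxtimes\Sigma)=R_i(\pi_0\boxtimes\Sigma).$$
Multiply both sides by $R_1(S_0^i\boxtimes\Sigma)$ and apply the Clebsch–Gordan formula. With $R_0=1$, this gives
$$R_{i+1}(\Sigma)\,R_{i-1}(\chi_1\chi_2\Sigma)=R_i(\chi_1\Sigma)\,R_i(\chi_2\Sigma)\prod_{j=0}^iR_1(\chi_1^j\chi_2^{i-j}\Sigma).$$
The result follows by induction on $i$, because
$$(j+1)(i+1-j)+j(i-j)=j(i+1-j)+(j+1)(i-j)+1.\qquad∎$$

Conditions (1)–(3) hold for every critical character $B$ of noncentral weight. For $n\le4$ the symmetric powers are automorphic by Gelbart–Jacquet, Kim–Shahidi and Kim. This gives the statement about the symmetric cube made in §1.

### 7.2. Potential automorphy, uniformly in $B$

In weight 2, every white point between two consecutive points of $S^n$ is central. So $B$ must come from §4, and we have to verify condition (1).

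**Proposition 7.2.** *Let $\pi$ come from a non-CM newform of weight 2. Let $K_0$ be an imaginary quadratic field and $E$ a Galois number field. Let $r\ge4$ and $c$ be integers. Then there exist:*

* *a totally real Galois field $F$, linearly disjoint from $EK_0$;*
* *primes $\ell,p$ unramified in $FK_0$, and a further prime $q$ split completely in $FK_0$;*
* *a supercuspidal representation $\varrho$ of $\mathrm{GL}_r(\mathbb Q_q)$,*

*with the following property. Let $F'\subset F$ with $F/F'$ solvable, and put $K=F'K_0$. Then $\pi$ has a base change to $F'$. Moreover, $\pi_K\boxtimes B_0$ is cuspidal automorphic for every cohomological conjugate self-dual cuspidal $B_0$ on $\mathrm{GL}_r(\mathbb A_K)$ such that:*

* *$B_0$ is unramified above $\ell p$, and is an unramified twist of $\varrho$ at a place above $q$;*
* *at each embedding, the distances between its Hodge numbers lie in $[2,c]$.*

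*Proof.* We use Taylor's switch between two primes. Fix an elliptic curve $E_0/\mathbb Q$ with CM by a field $K_1\ne K_0$. Choose a real quadratic field $F_1\not\subset EK_0K_1$ in which no prime dividing the level splits. The nebentypus is even, so over $F_1$ it becomes the square of a character. After twisting by that character, we may assume that the Galois representations of $\pi_{F_1}$ have cyclotomic determinant.

Choose distinct primes $\ell,p>\max(4r+2,\ c+2)$ at which all these data are unramified, with $\ell$ split completely in the coefficient field. Take them so large that:

* the image of the residual representation $\bar\rho:G_{F_1}\to\mathrm{GL}_2(\mathbb F_\ell)$ contains $\mathrm{SL}_2(\mathbb F_\ell)$, as Ribet's theorem allows;
* $E_0[p]$ is absolutely irreducible over $F_1K_0(\zeta_p)$.

Consider the geometrically connected curve over $F_1$ classifying elliptic curves $A$ with symplectic isomorphisms $A[\ell]\cong\bar\rho$ and $A[p]\cong E_0[p]$. It has real points, since both representations are odd.

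It also has points of good reduction over unramified extensions of the completions above $\ell p$. Above $p$, take $A=E_0$. Above $\ell$, the representation $\bar\rho$ is finite flat. If it is ordinary, realize its extension class by a Serre–Tate lift. Otherwise take a curve with supersingular reduction.

Moret-Bailly's theorem [BLGGT, Proposition 3.1.1] now gives such a curve $A$ over a totally real field $F\supset F_1$, with good reduction above $\ell p$. The field $F$ is Galois over $\mathbb Q$ and unramified at $\ell p$. It is linearly disjoint over $F_1$ from the compositum of $F_1EK_0$ with the fields cut out by $\bar\rho$ and $E_0[p]$.

Choose $q$ split completely in the compositum of all these fields. By Zsigmondy's theorem there is a prime $t$ modulo which $q$ has order $r$. Since $q\equiv1\pmod{\ell p}$, we have $t\ne\ell,p$. Let the parameter of $\varrho$ be induced from a character of the unramified extension of degree $r$ that has order $t$ on inertia.

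Let $B_0$ be as in the statement, and work over $FK_0$. Its Galois representations $r_\ell$ and $r_p$ are absolutely irreducible modulo $\ell$ and $p$ on a decomposition group above $q$. That group acts trivially on $\bar\rho$ and $E_0[p]$. Hence $E_0[p]\otimes\bar r_p$ and $\bar\rho\otimes\bar r_\ell$ are absolutely irreducible, even after adjoining $\zeta_p$ and $\zeta_\ell$ respectively.

All tensor factors are Fontaine–Laffaille. So the tensor products below are potentially diagonalizable [BLGGT, §1.4]. They are polarized and totally odd. They are regular, because the Hodge numbers of $B_0$ are at least 2 apart. By [BLGGT, Theorem 4.2.1], such a representation is automorphic if it is congruent to a potentially diagonalizable automorphic one.

The representation $V_pE_0\otimes r_p$ is automorphic, by quadratic base change and automorphic induction. Hence $V_pA\otimes r_p$ is automorphic, and therefore so is $V_\ell A\otimes r_\ell$. A second application of the theorem shows that $\pi\boxtimes B_0$ is automorphic over $FK_0$.

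The same argument with $B_0$ omitted treats $\pi$ itself. Solvable descent [BLGGT, Lemma 2.2.2] gives the assertions over $K$ and $F'$. Compatibility at all finite places follows from [Ca]. ∎

## 8. Proof of Theorem B

For CM forms, Deligne's conjecture is known for all symmetric powers and all Dirichlet twists, because it is known for Dirichlet and Hecke characters [De, Bl]. So assume that $f$ is not CM.

Put $h=\kappa-1$. Let $\pi$ satisfy $L(s,\pi)=L(s,f)$, and let $\omega$ be its central character. Its symmetric powers, and those of its base changes to totally real fields, are cuspidal automorphic [NT].

Fix $n$ and a Galois number field $E$. We will find a Galois field, linearly disjoint from $E$, such that the theorem holds for all $\sigma$ fixing it.

This suffices. Applying it successively to the conjugates of $f$, we get two linearly disjoint Galois fields $E_1,E_2$, each of which works for all conjugates. The automorphisms that work for all conjugates form a group. That group contains $\mathrm{Aut}(\mathbb C/E_1)$ and $\mathrm{Aut}(\mathbb C/E_2)$, so it is $\mathrm{Aut}(\mathbb C)$.

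### 8.1. Choices

Choose an imaginary quadratic field $K_0\not\subset E$, with quadratic character $\eta$.

If $\kappa\ge3$, put $F=\mathbb Q$. If $\kappa=2$, choose $a\ge2$ at least the total rank of the representations paired with $B$ in Proposition 7.1(2). Take $F$ from Proposition 7.2, with $r=2a$ and $c=n+2a(c(a)+2)$. This order of choices is legitimate because $c(a)$ does not depend on the field.

Choose a Hecke character $\chi$ of $K_0$ of type $(h,0)$ with $\chi|_{\mathbb A_{\mathbb Q}^\times}=\omega\eta$. Choose a prime $q_0$ that is inert in $K_0$ and split completely in $F$. After an anticyclotomic twist of finite order, we may assume that $\chi/\chi^c$ has order greater than $n$ on the units at $q_0$.

Let $f_0$ be the newform attached to $\pi_0=\mathrm{AI}(\chi)$. It has the same weight and nebentypus as $f$. Let $\sigma$ fix $FK_0$, and put
$$e^\pm=\partial\big(c^\pm(f)/c^\pm(f_0)\big).$$
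For $\xi=\xi_0|\cdot|^m$ with $\xi_0$ a Dirichlet character, put
$$D_i(\xi)=\frac{\partial L(0,\mathrm{Sym}^i\pi\otimes\xi)}{\partial L(0,\mathrm{Sym}^i\pi_0\otimes\xi)},\qquad\pm=(-1)^m\xi_0(-1).$$

The conjecture holds for $f_0$. So at a noncentral critical point, the conjecture for $f$, with its Dirichlet twist, is equivalent to
$$D_{2r}(\xi)=(e^+e^-)^{r(r+1)/2},\qquad D_{2r+1}(\xi)=(e^\pm)^{(r+1)(r+2)/2}(e^\mp)^{r(r+1)/2}.\tag{8.1}$$
For $D_1$ and $D_2$ this is known [Shi, St].

### 8.2. Period relations over CM fields

Let $F'\subset F$ with $F/F'$ solvable, and put $K=F'K_0$. Use the embeddings of $K$ that extend a fixed embedding of $K_0$. Let $\chi_1,\chi_2$ be the base changes of $\chi,\chi^c$.

Let $1\le t\le i\le n$. There is a $B$ satisfying the hypotheses of Proposition 7.1 for $S^i$, whose lowest point has position $t$ at every place and whose other points lie above $S^i$. If $\kappa\ge3$, take a character of noncentral weight, which exists because $h\ge2$. If $\kappa=2$, take $B=B_0\otimes\xi$ from §4, with the local conditions of Propositions 7.2 and 7.1(3).

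Relative to $\pi_K$, the lowest point of $\chi_1^j\chi_2^{i-1-j}B$ has position $0$, $1$ or $2$ according as $t-j$ is at most $0$, equal to $1$, or at least $2$. Its other points have position 2.

Put $y=y_1(1)$ and $\rho=y_1(2)$. Then $y_1(0)=\rho^{-1}$ by Proposition 5.3. Apply Propositions 7.1 and 5.3 to $B$, and also to a character above $S^i$. The second application cancels the contribution of the upper points of $B$. Writing $m_j=(j+1)(i-j)$, we obtain
$$y_i(t)=y^{\,t(i+1-t)}\ \rho^{\,\sum_{j<t-1}m_j-\sum_{j>t-1}m_j}.\tag{8.2}$$

Put $Q_i=\beta(S^i)/\beta(S_0^i)$, which equals $\prod_{t=1}^iy_i(t)$ by Proposition 5.3. Since $m_j=m_{i-1-j}$, the powers of $\rho$ cancel in this product. Thus
$$Q_i=Q_1^{\,i(i+1)(i+2)/6}.\tag{8.3}$$

### 8.3. Even powers

Let $n=2r$. Put $\mathrm{Ad}^{2j}\pi=\mathrm{Sym}^{2j}\pi\otimes\omega^{-j}$, and define
$$a_j(F')=\frac{\partial L(1,(\mathrm{Ad}^{2j}\pi\otimes\eta^{j+1})_{F'})}{\partial L(1,(\mathrm{Ad}^{2j}\pi_0\otimes\eta^{j+1})_{F'})}.$$
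All these $L$-values are finite and nonzero.

Choose an algebraic character $\mu$ of $K$ whose restriction to $\mathbb A_{F'}^\times$ is $\eta|\cdot|^{-1}$. Let $\Pi$ and $\Pi'$ be the twists of $S^i$ and $S_0^i$ by $(\mu/\chi_1)^i$. They are Hermitian. By Proposition 5.3 a common twist does not change the ratio of the $\beta$'s, so $\beta(\Pi)/\beta(\Pi')=Q_i$.

At a place above $q_0$, the constituents of $\Pi'$ remain distinct. So the local component group there equals the global one. We can therefore satisfy Arthur's multiplicity formula [KMSW] by choosing the local character at that place. Hence $\Pi'^u$ descends to a totally definite unitary group, and Proposition 6.1 applies.

Decomposing the symmetric and exterior squares of $\mathrm{Sym}^i$ gives
$$A(\Pi)=\prod_{j=0}^iL(1,(\mathrm{Ad}^{2j}\pi\otimes\eta^{j+1})_{F'}),$$
and similarly for $\Pi'$. Thus $Q_i=\prod_{j=1}^ia_j(F')$. Comparing with (8.3), we get
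$$a_r(F')=a_1(F')^{r(r+1)/2}.$$

By Solomon's induction theorem, the trivial character of $\mathrm{Gal}(F/\mathbb Q)$ is an integral combination $\sum n_H\mathrm{Ind}_H1$ with all $H$ solvable. So $a_j(\mathbb Q)=\prod_Ha_j(F^H)^{n_H}$ for each $j\le r$. Therefore
$$a_r(\mathbb Q)=a_1(\mathbb Q)^{r(r+1)/2}=(e^+e^-)^{r(r+1)/2}.$$
This is (8.1) for one critical twist.

It remains to pass to the other critical values. To the right of the centre, these are the values $L(m,\mathrm{Ad}^{2r}\pi\otimes\xi_1)$ with $1\le m\le h$ and $\xi_1(-1)=(-1)^{m+r}$.

Take two such pairs $(m,\xi_1)$. For each, choose a prime at which all data are unramified. If $m=1$, require also that the odd character $\eta^r\xi_1$ is nontrivial at that prime. Choose a Dirichlet character $\xi_2$ of sign $(-1)^{r+1}$, ramified at both primes. Then $\mathrm{Ad}^{2r}\pi$ and $\mathrm{Ad}^{2r}\pi_0$ are disjoint from both Eisenstein pairs $\xi_1|\cdot|^m\boxplus\xi_2$. Their $L$-values against these pairs are finite and nonzero.

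The upper white point $(m-\frac12,\frac12)$ lies between the black points $(0,0)$ and $(h,h)$. So both pairs fit one frame, and Corollary 5.2 applies. After cancelling the factor belonging to $\xi_2$, we see that $D_{2r}$ takes the same value at all critical twists to the right of the centre.

This proves (8.1) there. The critical values to the left follow from the compatibility of the conjecture with the functional equation [De, §5].

### 8.4. Odd powers

Now $\kappa\ge3$ and $K=K_0$.

By Shimura [Shi], the period of a critical value of $L(s,f\times g)$, for $g$ of larger weight, depends on $f$ only through its weight and nebentypus. Hence $\rho=1$. For a noncentral critical twist $\xi$ of $f$ we have
$$y=R_1(\xi_K)=D_1(\xi)D_1(\xi\eta)=e^+e^-.$$
So (8.2) gives $y_{2r}(r)=(e^+e^-)^{r(r+1)}$.

Let $\xi$ be noncentral and critical for $\mathrm{Sym}^{2r+1}\pi$. Apply Lemma 2.1 and Corollary 5.2 over $\mathbb Q$ to $\mathrm{Sym}^{2r}\pi$ and $\mathrm{Sym}^{2r}\pi_0$, paired with $\pi\otimes\xi$ and $\pi_0\otimes\xi$. We have
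$$\mathrm{Sym}^{2r}\pi_0=(\omega\eta)^r\ \boxplus\ \mathop{\boxplus}_{j<r}\mathrm{AI}\big(\chi^j(\chi^c)^{2r-j}\big).$$
So the computation of Proposition 7.1 gives
$$D_{2r+1}(\xi)\,D_{2r-1}(\omega\xi)=R_{2r}(\chi_1\xi_K)\ D_1((\omega\eta)^r\xi)\prod_{j<r}R_1(\chi_1^j\chi_2^{2r-j}\xi_K).$$

The first factor on the right is $y_{2r}(r)$, and each factor in the last product is $\rho=1$. Both $\omega$ and $\eta$ have sign $-1$ in the sense of §8.1. Therefore
$$D_{2r+1}(\xi)\,D_{2r-1}(\omega\xi)=(e^+e^-)^{r(r+1)}e^\pm .$$
Since $\omega\xi$ has sign $\mp$, (8.1) follows by induction on $r$.

Finally, let $m$ be central. Then $\kappa\ge4$, so $m+1$ is also critical. The representation $\mathrm{Sym}^{2r+1}\pi$ is of symplectic type. By [JST], for every critical $m'$ and every Dirichlet character $\xi_0$, with Gauss sum $G(\xi_0)$, the number
$$\frac{L(m',\mathrm{Sym}^{2r+1}\pi\otimes\xi_0)}{\big((2\pi i)^{m'}G(\xi_0)\big)^{r+1}}$$
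is a Galois-equivariant multiple of a period that depends only on $\pi$, $r$ and the sign $(-1)^{m'}\xi_0(-1)$. Deligne's periods transform in the same way. So the conjecture at $m+1$ for an odd $\xi_0$, which we have proved, implies the conjecture at $m$. This completes the proof of Theorem B. ∎

Corollary C follows from the modularity of elliptic curves over $\mathbb Q$. Up to $\mathbb Q^\times$ one has $\delta=(2\pi i)^{-1}$ and $c^+c^-=(2\pi i)^{-2}\Omega^+\Omega^-$.
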